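\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lh}{\widehat{L}}
\newcommand{\Zh}{\widehat{Z}}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Last Branching in Directed Last Passage Percolation\\ in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study directed polymers of maximal length in a $d+1$ dimensional marked
Poisson environment with quadratic elastic energy. For every $d\geq1$, and with
no unproved hypothesis, we show that the last branching of two polymers with a
common origin is determined, up to constant factors, by the transversal
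fluctuations of a single polymer. Thus maximizers with nearby end points
coalesce as soon as their wandering permits. We also determine the density of
branches up to constants.
\end{abstract}

{\sc Running Title: }Last Branching in Any Dimension

\section{Introduction and main result}

An elastic line in a random medium settles into its state of lowest energy. If
one end is held fixed and the other is moved, the optimal lines form a tree. In
the scaling picture of directed polymers~\cite{FH} this tree has only one
characteristic width, the transversal fluctuation $w(t)\simeq t^\xi$ of a line of
duration $t$. Two lines at distance $w(t)$ should merge within a time of order
$t$. In the plane this is plausible, since lines which exchange their order must
meet. With two or more transversal directions they can pass each other, and
nothing obvious prevents many branches from running side by side through a tube
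of width $w(t)$.

For Hammersley's planar model, where $\xi=2/3$, Ferrari and Spohn~\cite{FS}
proved that two maximizers cannot branch too late, and they bounded the number of
branches from below. They left open whether the branching point is non-degenerate
when the end points are $t^{2/3}$ apart. For exactly solvable planar models the
scale of coalescence is now well understood~\cite{Pi,BSaS,Zh,SS,BBS}, and so is
the number of disjoint maximizers~\cite{BHS}. For other planar models there are
qualitative and power law results~\cite{LN,BCK,DEP}. These works rely on the
ordering of paths in the plane. In higher dimension the closest result known to
us is due to Alexander~\cite{Al23}. Assuming curvature of the limit shape, power
law growth of the fluctuations, and exponential tails on their scale, he bounds
the density of branches from above by the conjectured order times a power of a
logarithm. His coalescence estimate is for the plane only.

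We will establish the scaling picture in every dimension for the following model.
Let $\omega$ be a Poisson process on $(\Z+\frac12)\times\R^d\times\R$, with
intensity $dz\,e^{-u}du$ in each layer $\{i\}\times\R^d\times\R$. We call $z$ the
position and $u$ the weight of a point. For integers $s<t$, a \emph{directed
polymer} $\pi:[s,t]\to\R^d$ from $(x,s)$ to $(y,t)$ visits one point of $\omega$
in each intermediate layer and is linear in between. Its \emph{length} is
\begin{equation}
l(\pi)=\sum_i (u_i-\mu)-\frac12\int_s^t|\dot\pi(\tau)|^2\,d\tau ,
\end{equation}
where the $u_i$ are the visited weights. The maximal length is denoted by
$L(x,s;y,t)$, and polymers attaining it are \emph{maximizers}. We write
$L_n(x,y)=L(x,0;y,n)$ and $L_n=L_n(0,0)$. The constant $\mu$ does not affect the
maximizers, and we choose it so that $\E L_n/n\to0$. Quadratic actions of this
kind arise for the randomly forced Burgers equation~\cite{BCK,Ba} and for minimal
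surfaces in a random environment~\cite{DEHP}. The largest weight in a bounded
region has a Gumbel law, as in~\cite{BD}.

Since $\xi$ is not known to exist, we work with the scale itself,
$$\sigma(n)=(\Var L_n)^{1/2},\qquad w(n)=(n\,\sigma(n))^{1/2}.$$
Throughout, $c$ and $C$ are positive constants which depend only on $d$ and may
change from line to line. For integers $0<s<t$ and $n=\min(s,t-s)$ we will show
that the maximizer $\pi$ from $(0,0)$ to $(y,t)$ satisfies, for all $A>0$,
\begin{equation}\label{trans}
\Pb\big(|\pi(s)-sy/t|\geq A\,w(n)\big)\leq Ce^{-cA^2},\qquad
\Pb\big(|\pi(s)-sy/t|\leq A\,w(n)\big)\leq CA^d .
\end{equation}
So $w$ is indeed the size of the transversal fluctuations.

Now let $\pi_1,\pi_2$ be the maximizers from $(0,0)$ to $(y_1,t)$ and $(y_2,t)$.
Their \emph{last branching time} $J$ is the time of their last common Poisson
point, with $J=0$ if there is none. They coincide on $[0,J]$. One expects them to
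be still together at time $s$ precisely when the two straight lines to the end
points are closer than the transversal fluctuations at that time. This is our
main result.

\begin{thm}\label{thm1}
For every $d\geq1$ there is a $\kappa>0$ such that the following holds. Let
$0<s<t$ be integers, $y_1,y_2\in\R^d$, and
$$n=\min(s,t-s),\qquad \rho=\frac{s}{t}\,\frac{|y_1-y_2|}{w(n)} .$$
Then
\begin{itemize}
\item[i)] $\Pb(J>s)\leq Ce^{-c\rho^2}$,
\item[ii)] $c\min(\rho,1)\leq\Pb(J<s)\leq C(\rho+n^{-1})^\kappa$.
\end{itemize}
\end{thm}

The essential statement is the upper bound in $ii)$. For $|y_1-y_2|=w(t)$ the
theorem, together with Proposition~\ref{scale} below, shows that every limit law
of $J/t$ is carried by the open interval $(0,1)$ and is not a point mass. This is
the behavior conjectured in~\cite{FS} for the plane. If $w(n)=n^{\xi+o(1)}$ and
$|y_1-y_2|=t^\nu$, then in probability
$$t-J=t^{\nu/\xi+o(1)}\ \textrm{ for }0<\nu<\xi,\qquad
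J=t^{(1-\nu)/(1-\xi)+o(1)}\ \textrm{ for }\xi<\nu<1 .$$
We do not prove that $\xi$ exists, and our $\kappa$ is not meant to be optimal.

A second way to describe the tree is through its cross-sections. The positions at
time $s$ of \emph{all} maximizers from the origin to $\R^d\times\{t\}$ form a
stationary point process. In the last section we prove that its intensity
$\varrho_t(s)$ satisfies
\begin{equation}\label{dens}
c\,w(n)^{-d}\leq\varrho_t(s)\leq C\,w(n)^{-d},\qquad n=\min(s,t-s).
\end{equation}

Our substitute for planarity is simple. A time slab contains an exceptionally
long polymer with small probability. It contains two disjoint ones with a much
smaller probability, by the BK inequality. If there is one, then every maximizer
passing nearby must be almost as long in that slab, and so any two of them meet.
To use this on every scale one needs estimates on $L$ which are sharp up to
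constants, including polynomial growth of $\sigma$. Such estimates were obtained
for rotation invariant planar models in~\cite{BSS23}; see~\cite{Ch,DEHP} for
versions of the relation between $w$ and $\sigma$ in general dimension. In
Section~2 we derive what we need from convexity. This is the step for which the
particular intensity $e^{-u}du$ matters.

\section{Fluctuations of the length}

We begin with some elementary facts. For all $\e>0$ and $v\in\R$, a layer has
only finitely many points with $u\geq\e|z|^2-v$. Hence maximizers exist and $L$
is continuous in the end points. The weights have a density, so almost surely the
maximizer between any two Poisson points is unique. The same is true if one or
both are replaced by fixed end points. Since straightening a corner increases the
length,
$$L(x,r;y,t)=\max_z\,[L(x,r;z,s)+L(z,s;y,t)],\qquad r<s<t .$$
The law of $\omega$ is invariant under reflections of time and space, and under
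translating each layer by its own vector. If this vector is an affine function of
time we speak of a \emph{shear}. Shears map maximizers to maximizers and show
that
$$\Lh_n(x,y)=L_n(x,y)+|y-x|^2/2n$$
is a stationary field on $\R^{2d}$. For a single step, $\Lh_1(x,y)=V((x+y)/2)$
with $V(x)=\max(u-\mu-2|z-x|^2)$, and
\begin{equation}\label{one}
\max(u-4|z|^2)-C\leq V(x)\leq\max(u-|z|^2)+C\qquad\textrm{for }|x|\leq1 .
\end{equation}
All these maxima have distribution functions of the form $\exp(-ce^{-v})$.
Bounding each weight by the largest one in its unit cube and summing over
sequences of cubes gives $\E e^{L_n/2}\leq C^n$. So by superadditivity $\mu$ is
well defined, and $\E L_n\leq0$.

We use four classical inequalities. Here $\Phi$ is the standard normal
distribution function.

\medskip\noindent
1. {\it Pr\'ekopa}~\cite{Pr}: marginals of log-concave functions are log-concave.
If $\Pb$ has a log-concave density and
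$\mathcal C\supset(1-\e)\mathcal A+\e\mathcal B$ with $0<\e<1$, then
$\Pb(\mathcal C)\geq\Pb(\mathcal A)^{1-\e}\Pb(\mathcal B)^\e$.

\noindent
2. {\it Ehrhard}~\cite{Eh}: if $X$ is a convex function of a Gaussian vector,
then $\Phi^{-1}(\Pb(X\leq v))$ is concave in $v$.

\noindent
3. {\it BK}~\cite{vdB}: for increasing events witnessed by finitely many Poisson
points, the probability that they all occur with disjoint witnesses is at most
the product of their probabilities. (Infinite intensity is covered by a monotone
limit.)

\noindent
4. {\it Harris}~\cite{LP}: decreasing events of a Poisson process are positively
correlated.

\medskip
The goal of this section is the following.

\begin{prop}\label{scale}
There are $\alpha>0$ and a nondecreasing function $S$ with $cS\leq\sigma\leq CS$
such that for $1\leq m\leq n$:
\begin{itemize}
\item[i)] $c\,(n/m)^\alpha\leq S(n)/S(m)\leq C\,(n/m)^{1/2}$.
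\item[ii)] There is a variable $\Xi\geq1$, determined by the layers in $[0,n]$,
with $\E e^{c\,\Xi}\leq C$ and
$$|\Lh_n(x,y)|\leq CS(n)\Big(\Xi+\frac{|x|+|y|}{\sqrt{nS(n)}}\Big)
\quad\textrm{for all }x,y\in\R^d .$$
\item[iii)] $\E|L_n|\leq S(n)$, and $\Pb(L_n\geq AS(n))\geq e^{-CA^2}$ for all
$A\geq1$.
\end{itemize}
\end{prop}

A polymer from $(0,0)$ to $(0,n)$ is described by its \emph{data}
$\theta=(z_i,u_i)_{i\leq n}\in\R^{(d+1)n}$. The length of any portion of it is a
concave function of $\theta$.

\begin{lem}\label{convex}
The data of the maximizer from $(0,0)$ to $(0,n)$ have a log-concave density.
Moreover $\Phi^{-1}(\Pb(L_n\leq v))$ is concave in $v$.
\end{lem}
\begin{proof}[\sc Proof]
By Mecke's formula~\cite{LP} the density is $e^{-\sum u_i}$ times the probability
that $\theta$ is a maximizer after its points have been added to $\omega$.
Translate the $i$-th layer by $-z_i$. A competitor is then given by a nonempty
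set $I$ of layers and Poisson points $(\zeta_i,v_i)$, $i\in I$. We put
$\zeta_i=0$ for $i\notin I$. With $\mathcal E(z)$ the elastic energy, a positive
definite quadratic form, the probability in question is $\Pb(H\leq0)$, where
$$H=\max\Big[\sum_{i\in I}(v_i-u_i)-\mathcal E(z+\zeta)+\mathcal E(z)\Big].$$
Divide $[-k,k]^d$ into cubes of side $1/k$. In each layer keep only the heaviest
point of each cube and move it to the center. The retained weights are
independent Gumbel variables, whose density is log-concave. The resulting maximum
$H^{(k)}$ is jointly convex in $\theta$ and these weights, because
$\mathcal E(z+\zeta)-\mathcal E(z)$ is affine in $z$. By Pr\'ekopa's theorem
$\Pb(H^{(k)}\leq0)$ is log-concave in $\theta$. Only finitely many competitors
matter, uniformly in $k$, so $H^{(k)}\to H$ almost surely. Since $H$ has no
atoms, the first claim follows.

The Gumbel law is a limit of normalized maxima of Gaussian variables. So by
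Ehrhard's inequality $\Phi^{-1}(\exp(-e^{-v}))$ is concave, which means that a
Gumbel variable is a convex function of a Gaussian one. The discretized $L_n$ is
convex and increasing in the weights, hence a convex function of a Gaussian
vector. Apply Ehrhard's inequality again and let $k\to\infty$.
\end{proof}

Let $p\geq2$ be an integer, to be chosen large, and $b=2^p$. \emph{Until $p$ is
fixed in Lemma~\ref{double}, no constant depends on $p$.} We use the Orlicz norm
$$\|X\|=\inf\{a>0:\ \E e^{p|X|/a}\leq e^p\}.$$
It satisfies $\|1\|=1$, $\E|X|\leq\|X\|$, $\Pb(|X|>2\|X\|)\leq e^{-p}$ and, by
Jensen's inequality,
\begin{equation}\label{max}
\big\|\max_{i\leq N}|X_i|\,\big\|\leq(1+p^{-1}\log N)\max_{i\leq N}\|X_i\| .
\end{equation}
Thus a maximum over $b^C$ variables costs only a constant factor. For real
$r\geq1$ define
$$S(r)=\max_{1\leq m\leq r}\|L_m\| .$$
We have $S(3)\leq Cp$. Since $\E e^{L_1}=\infty$, both $S(1)$ and
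$\|L_1-\med L_1\|$ are at least $p$, where $\med$ denotes the median. The use of
Ehrhard's inequality in the next lemma is as in~\cite{PV}.

\begin{lem}\label{tail}
For $X=L_n-\med L_n$ and $A\geq1$ one has $\Pb(X\geq A\|X\|)\geq e^{-32A^2p}$.
\end{lem}
\begin{proof}[\sc Proof]
By Lemma~\ref{convex}, $X$ has the law of $f(g)$, with $g$ standard Gaussian, $f$
convex and increasing, and $f(0)=0$. Let $q=f(\sqrt p)$. Convexity gives
$f(A\sqrt p)\geq Aq$ and $f(-A\sqrt p)\geq-Aq$ for $A\geq1$. Also $\Pb(X\geq v)$
is log-concave in $v$, since the length is concave in the data. It equals $1/2$
at $v=0$ and is at most $e^{-p/2}/2$ at $v=q$. These facts give
$\Pb(|X|\geq Aq)\leq e^{-Ap/2}$ for $A\geq1$. Hence
$\E e^{p|X|/4q}\leq e^{p/4}+e^{-p/4}\leq e^p$, that is $\|X\|\leq4q$. So the
probability to be estimated is at least $\Pb(g\geq4A\sqrt p)\geq e^{-32A^2p}$.
\end{proof}

Call a pair $(n,\Sigma)$ \emph{admissible} if $S(3nb^{-k})\leq2^{-k}\Sigma$ for
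all $k\geq0$ with $3nb^{-k}\geq1$. The next lemma is a chaining estimate in the
manner of~\cite{BSS14}.

\begin{lem}\label{chain}
Let $(n,\Sigma)$ be admissible and $r=\sqrt{n\Sigma}$. There is a variable
$\Xi\geq1$, determined by the layers in $[0,n]$, with $\|\Xi\|\leq C$ and
$|\Lh_n(x,y)|\leq\Sigma\,(\Xi+(|x|+|y|)/r)$ for all $x,y$.
\end{lem}
\begin{proof}[\sc Proof]
We first show that for $n/3\leq m\leq n$
\begin{equation}\label{conn}
\big\|\sup_{|x|\leq r}L_m(x,0)_-\big\|\leq C\Sigma .
\end{equation}
Let $\tau_k=\lceil mb^{-k}\rceil$, and let $k_1$ be the first index with
$\tau_k=1$. Put $x_0=0$, and for $k\geq1$ let $x_k$ be a point of
$(2b)^{-k/2}r\,\Z^d$ nearest to $x$. We go from $(x,0)$ to $(0,m)$ through the
points $(x_k,\tau_k)$, $k=k_1,\ldots,0$. The piece from $\tau_{k+1}$ to $\tau_k$
has duration between $nb^{-k}/6$ and $nb^{-k}$. Its quadratic term is therefore
at most $C2^{-k}\Sigma$, and its $\Lh$ has norm at most $2^{-k}\Sigma$. There are
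at most $e^{C(k+1)p}$ choices for its end points. By (\ref{max}) these pieces
contribute at most $C\sum_k(k+1)2^{-k}\Sigma$. For the step from time $0$ to time
$1$, note that $n\leq3b^{k_1}$ and $p\leq S(1)\leq2^{1-k_1}\Sigma$. So its
quadratic term is at most $C\Sigma$, and by (\ref{one}) and (\ref{max})
\begin{equation}\label{onesup}
\big\|\sup_{|z|\leq Cr}|V(z)|\,\big\|\leq C(p+\log r)
\leq C(k_1+1)p+C\log\Sigma\leq C\Sigma .
\end{equation}
This proves (\ref{conn}).

Let $|x|,|y|\leq r$. For $n\geq2$ we bound $L_n(x,y)$ from below by passing
through $(0,\lfloor n/2\rfloor)$, and from above by
$$L(0,-n;0,2n)-L(0,-n;x,0)-L(y,n;0,2n).$$
With (\ref{conn}) this gives $\|\sup_{|x|,|y|\leq r}|\Lh_n(x,y)|\,\|\leq
C_0\Sigma$. For $n=1$ the same follows from (\ref{onesup}). Finally tile
$\R^{2d}$ by cubes of side $r/\sqrt d$, indexed by $j\in\Z^{2d}$, and let $X_j$
be the supremum of $|\Lh_n|/\Sigma$ over the $j$-th cube. By stationarity
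$\|X_j\|\leq C_0$. We may take $\Xi=C+\max_j(X_j-c|j|)$. Then
$\E e^{p\,\Xi/C_0}\leq e^{Cp}$, and $\|\Xi\|\leq C$ by Jensen's inequality.
\end{proof}

We record two devices. If $(\ell,\Sigma')$ is admissible and $\ell\leq n$, then
prolonging polymers by a time $\ell$ at both ends gives
\begin{equation}\label{ext}
\sup_{|x|,|y|\leq\sqrt{\ell\Sigma'}}\Lh_n(x,y)\leq L(0,-\ell;0,n+\ell)+Y,
\qquad\|Y\|\leq C\Sigma' .
\end{equation}
Next tile $\R^d$ by cubes of side $a$, and let
$\Zh=\sup_{x,y\in[0,a]^d}\Lh_n(x,y)$. Summing over the cubes visited at the times
$n,2n,\ldots,Mn$ and using independence, we get for $\lambda>0$
\begin{equation}\label{coarse}
\E e^{\lambda L_{Mn}}\leq\Theta^M,\qquad
\Theta=C\Big(1+\frac{n}{\lambda a^2}\Big)^{d/2}\,\E e^{\lambda\Zh}.
\end{equation}
Since $\E L_{Mn}/M\to0$, necessarily $\Theta\geq1$. Arguments of this type go
back to~\cite{Al93}.

\begin{lem}\label{plant}
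Let $j\geq0$ and suppose that $S(b^{i+1})\geq2S(b^i)$ for $0\leq i<j$. Then there
is an $m\leq b^j$ such that $\Pb(L_m\geq AS(b^j))\geq e^{-CA^2p}$ for all
$A\geq1$.
\end{lem}
\begin{proof}[\sc Proof]
Let $\Sigma=S(b^j)$. For $m\leq b^j$ we have $|\med L_m|\leq2\Sigma$. By
Lemma~\ref{tail} it suffices to find such an $m$ with
$\|L_m-\med L_m\|\geq c\Sigma$. Let $k\geq2$ be a constant, fixed below, and
$\Sigma'=2^{1-k}\Sigma$. If $\Sigma'<S(3)$, then $\Sigma\leq C2^kp$ and $m=1$
will do.

Otherwise choose $m\leq b^j$ with $\|L_m\|=\Sigma$. Then $m>3$ and $m>b^{j-1}$.
Let $\ell=\lceil b^{j-k}\rceil$ and $n=m-2\ell\geq\ell$. The pair
$(\ell,\Sigma')$ is admissible. Take $a=\sqrt{\ell\Sigma'/d}$. By (\ref{ext}),
$\Zh-\med L_m$ is bounded above by a variable of norm at most
$$\beta=\|L_m-\med L_m\|+C\Sigma'\leq C\Sigma .$$
With $\lambda=p/\beta$ we have $n/\lambda a^2\leq C(2b)^k$. So $\Theta\geq1$
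yields $\med L_m\geq-Ck\beta$. On the other hand $\E L_m\leq0$ yields
$\med L_m\leq\beta$. Therefore
$$\Sigma=\|L_m\|\leq Ck\big(\|L_m-\med L_m\|+2^{-k}\Sigma\big),$$
and we fix $k$ so that $Ck2^{-k}\leq1/2$.
\end{proof}

We now show that $S$ must grow. If it did not, the length accumulated along a
maximizer would be a bounded function of time over many scales. The following
deterministic lemma says that such a function can rarely have even a small jump
which is visible on most scales. Log-concavity will allow us to insert such a
jump anywhere. The telescoping of maxima is an idea of Dekking and
Host~\cite{DH}, and the conflict between rigidity and insertion is familiar from
point processes~\cite{GP}.

Let $N=64^{K+1}$. A function $h$ on $\{0,\ldots,N\}$ is extended to $\Z$ by its
values at $0$ and $N$. For $1\leq\tau\leq N$ and $1\leq k\leq K$ put
$$Y_k(\tau)=\max_{\tau\leq i'<\tau+64^k}\ \min_{\tau-64^{k+1}\leq i<\tau}
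\big(h(i')-h(i)\big).$$
Given $\Delta>0$, call $\tau$ \emph{ordinary} if $Y_k(\tau)\geq-32\Delta/K$ for
at least $3K/4$ values of $k$. Call it a \emph{jump} if $Y_k(\tau)>4\Delta/K$ for
at least $3K/4$ values of $k$.

\begin{lem}\label{rigid}
If $\max h-\min h\leq\Delta$, then at least $N/2$ of the $\tau$ are ordinary and
at most $2^{-K}N$ are jumps.
\end{lem}
\begin{proof}[\sc Proof]
Let $H_k(\tau)$ be the maximum of $h$ on $[\tau,\tau+64^k)$, so that
$Y_k(\tau)=H_k(\tau)-H_{k+1}(\tau-64^{k+1})$. Then
$Y_k(\tau)_-\leq H_{k+2}(\tau-64^{k+1})-H_k(\tau)$. Shifting the summation
variable and telescoping in $k$,
$$\sum_{\tau,k}Y_k(\tau)_-\leq\sum_{\tau,k}\big(H_{k+2}(\tau)-H_k(\tau)\big)
+\Delta\sum_k64^{k+1}\leq4N\Delta .$$
So at most $NK/8$ pairs have $Y_k(\tau)<-32\Delta/K$, which gives the first
claim.

Let $\eta=4\Delta/K$. For each $\tau$, at most $K/4$ values of $k$ have
$H_{k+1}(\tau)>H_k(\tau)+\eta$. Hence for a jump there is a set $\mathcal K$ of
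at least $K/2$ indices such that
\begin{equation}\label{por}
Y_k(\tau)>\eta\ \textrm{ and }\ H_{k+1}(\tau)\leq H_k(\tau)+\eta
\qquad\textrm{for all }k\in\mathcal K .
\end{equation}
Fix $\mathcal K$ and $k\in\mathcal K$. Two solutions of (\ref{por}) cannot
satisfy $64^k\leq\tau'-\tau\leq63\cdot64^k$, since this would give
$$H_k(\tau')>H_{k+1}(\tau'-64^{k+1})+\eta\geq H_k(\tau)+\eta
\geq H_{k+1}(\tau)\geq H_k(\tau').$$
So in an interval of $64^{k+1}$ integers the solutions meet at most $3$ of the
$64$ consecutive subintervals of size $64^k$. There are thus at most
$(3/64)^{K/2}N$ solutions. Summing over the at most $2^K$ sets $\mathcal K$
proves the second claim.
\end{proof}

\begin{lem}\label{double}
One can choose $p$, depending only on $d$, so that $S(b^{j+1})\geq2S(b^j)$ for
all $j\geq0$.
\end{lem}
\begin{proof}[\sc Proof]
Let $p=6K+8$ with $K>37$, so that $N=b/4$. Suppose that the inequality first
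fails at $j$, and put $\Sigma=S(b^j)$. Then $(n,2\Sigma)$ is admissible whenever
$3n\leq b^{j+1}$. Take $m$ from Lemma~\ref{plant}. For a polymer from $(0,0)$ to
$(0,Nm)$ let $h(i)$ be the length of its portion on $[0,im]$. Put
\begin{align*}
U_i&=\max\big\{|L(0,0;0,im)|,\ \sup\nolimits_yL(0,0;y,im)\big\},\\
U_i'&=\max\big\{|L(0,im;0,Nm)|,\ \sup\nolimits_yL(y,im;0,Nm)\big\},
\end{align*}
with $U_0=U_N'=0$. By Lemma~\ref{chain} and (\ref{max}) there is a constant
$D\geq1$ such that, with probability at least $1-e^{-p}$, all $U_i$ and $U_i'$
are at most $D\Sigma$. In that case the maximizer has
$-2D\Sigma\leq h\leq D\Sigma$. Put $\Delta=3D\Sigma$. Let $\mathcal A_\tau$ be
the set of data for which $\tau$ is ordinary, and $\mathcal C_\tau$ the set for
which it is a jump. Under the law of the maximizer, Lemma~\ref{rigid} gives
\begin{equation}\label{avg}
\frac1N\sum_\tau\Pb(\mathcal A_\tau)\geq\frac14,\qquad
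\frac1N\sum_\tau\Pb(\mathcal C_\tau)\leq2^{-K}+e^{-p}.
\end{equation}

Let $\mathcal B_\tau$ be the set of data with $h(i')-h(i)\geq\Delta$ for all
$i<\tau\leq i'$. Suppose that $U_i,U'_{i'}\leq D\Sigma$ for all $i<\tau\leq i'$,
and that $L(0,(\tau-1)m;0,\tau m)\geq7D\Sigma$. Then the maximizer has
$h(N)\geq5D\Sigma$, $h(i)\leq D\Sigma$ and $h(N)-h(i')\leq D\Sigma$, so it lies
in $\mathcal B_\tau$. The two events just assumed are independent. By
Lemma~\ref{plant} we obtain $\Pb(\mathcal B_\tau)\geq e^{-Cp}$.

Now let $\e=37/K$, $\theta\in\mathcal A_\tau$ and $\theta'\in\mathcal B_\tau$.
The increments $h(i')-h(i)$ are concave in the data. Hence at
$(1-\e)\theta+\e\theta'$ the value of $Y_k(\tau)$ is at least $1-\e$ times its
value at $\theta$, plus $\e\Delta$. This is at least $5\Delta/K$ for $3K/4$
values of $k$. So $(1-\e)\mathcal A_\tau+\e\mathcal B_\tau\subset\mathcal
C_\tau$, and by Lemma~\ref{convex}
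$$\Pb(\mathcal C_\tau)\geq\Pb(\mathcal A_\tau)\,e^{-Cp\e}
\geq c\,\Pb(\mathcal A_\tau),$$
with $c$ independent of $K$. For large $K$ this contradicts (\ref{avg}).
\end{proof}

\begin{proof}[\sc Proof of Proposition~\ref{scale}]
We fix $p$ as in Lemma~\ref{double}. That lemma gives the lower bound in $i)$
with $\alpha=1/p$, and shows that $(n,\Sigma)$ is admissible for $\Sigma=2S(3n)$.
With $a=\sqrt{n\Sigma/d}$ and $\lambda=c/\Sigma$, Lemma~\ref{chain} gives
$\Theta\leq C$ in (\ref{coarse}).

Let $b^j\geq n$, $M=\lceil b^j/n\rceil$, and take $m\leq b^j$ from
Lemma~\ref{plant}. We have $L_{Mn}\geq L_m+L'$, where $L'=L(0,m;0,Mn)$ is
independent of $L_m$ and $\E L'\geq-MS(n)$. Hence
$\E e^{\lambda L_m}\leq C^M$. Lemma~\ref{plant} with $A=\sqrt M$ now gives
$\lambda\sqrt M\,S(b^j)\leq CM$, that is $S(b^j)\leq C\sqrt M\,S(3n)$. This
implies the upper bound in $i)$. In particular $S(3n)\leq CS(n)$, and $ii)$
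follows from Lemma~\ref{chain}.

For $iii)$ let $b^j\leq n<b^{j+1}$ and take $m$ from Lemma~\ref{plant}. Use
$L_n\geq L_m+L(0,m;0,n)$, where the last term is at least $-2S(n)$ with
probability at least $1/2$. Finally $iii)$ and $\E L_n\leq0$ give
$\sigma\geq cS$, while $\sigma\leq CS$ holds by the definition of $S$.
\end{proof}

From now on we redefine $w(n)=\sqrt{nS(n)}$. This only changes constants.

\section{Last branching}

We prove Theorem~\ref{thm1} by means of two lemmas. The first locates the
maximizers, following Newman's dyadic scheme~\cite{Ne}. The second forces them to
meet in a single slab.

Let a maximizer have positions $x_-,x,x_+$ at three integer times whose
successive differences lie in $[n/2,3n]$. Let $\bar x$ be the linear
interpolation of $x_\pm$ at the middle time, and let $\Xi,\Xi'$ be the variables
of Proposition~\ref{scale} $ii)$ for the two intervals. Passing through $\bar x$
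instead of $x$ saves at least $|x-\bar x|^2/3n$ in the quadratic terms, and this
must be compensated by $\Lh$. Hence for every $\e>0$
\begin{equation}\label{three}
|x-\bar x|\leq\e\,(|x_-|+|x|+|x_+|)+C_\e\,w(n)\sqrt{\Xi+\Xi'} .
\end{equation}

Given integers $\ell\geq1$ and $T\geq2\ell$, define $K$ by
$2^{K-1}\ell\leq T<2^K\ell$. Put $t_0=0$, $t_k=2^{k-1}\ell$ for $1\leq k<K$, and
$t_K=T$. We call $[t_{k-1},t_k]$ the $k$-th \emph{slab} and write $\Xi_k$ for its
variable. The $\Xi_k$ are independent. Let $S_k=S(t_k)$, $w_k=w(t_k)$, and for a
maximizer $\pi$ let $x_k=\pi(t_k)$.

\begin{lem}\label{loc}
Let $0\leq j<k<j'\leq K$. Every maximizer on $[t_j,t_{j'}]$ satisfies
$$|x_k|\leq C\Big(2^{(k-j)/4}|x_j|+2^{-7(j'-k)/8}|x_{j'}|
+w_k\max_{j<i\leq j'}2^{-|i-k|/8}\sqrt{\Xi_i}\Big).$$
\end{lem}
\begin{proof}[\sc Proof]
Let $\psi(\tau)=(\tau/t_k)^{1/4}+(\tau/t_k)^{7/8}$. By strict concavity of the
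two powers, the linear interpolation of $\psi(t_{i\pm1})$ at $t_i$ is at most
$(1-c)\psi(t_i)$. Also $\psi(t_{i\pm1})\leq4\psi(t_i)$. Let
$X=\max_{j<i<j'}|x_i|/\psi(t_i)$ be attained at $i$. By (\ref{three}),
$$X\leq(1-c+9\e)X+\frac{2|x_j|}{\psi(t_{j+1})}+\frac{2|x_{j'}|}{\psi(t_{j'-1})}
+C_\e\frac{w_i}{\psi(t_i)}\sqrt{\Xi_i+\Xi_{i+1}} .$$
Proposition~\ref{scale} $i)$ gives $w_i/\psi(t_i)\leq C2^{-|i-k|/8}w_k$. Choose
$\e=c/18$ and use $|x_k|\leq2X$.
\end{proof}

Taking $j=0$, $k=1$, $j'=K$ we obtain, for $T\geq2\ell$,
\begin{equation}\label{local}
\Pb\big(\exists\textrm{ maximizer with }|\pi(0)|\leq w(\ell),\ \pi(T)=0,\
|\pi(\ell)|\geq Aw(\ell)\big)\leq Ce^{-cA^2}.
\end{equation}
By a shear and time reversal this proves the first bound in (\ref{trans}).

For a polymer $\pi$ on $[0,n]$ put
$\hat l(\pi)=l(\pi)+|\pi(n)-\pi(0)|^2/2n$ and
$R(\pi)=\max(|\pi(0)|,|\pi(n)|)/w(n)$. Let
$Z=\max_{|x|,|y|\leq w(n)}\Lh_n(x,y)$. For $B\geq1$ we call $\pi$
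\emph{$B$-competitive} if
$$\hat l(\pi)\geq Z+\big(R(\pi)^2/B-B\big)S(n).$$

\begin{lem}\label{meet}
For each $B\geq1$ there is a $c_B>0$ such that, for all $n$, with probability at
least $c_B$ any two $B$-competitive polymers have a Poisson point in common.
\end{lem}
\begin{proof}[\sc Proof]
Let $F(v)=\Pb(Z\geq vS(n))$. By Proposition~\ref{scale},
\begin{equation}\label{F}
e^{-Cv^2}\leq F(v)\leq Ce^{-cv}\qquad\textrm{for }v\geq1 .
\end{equation}
For $v\geq B$ let $G_v$ be the increasing event that some polymer has
$\hat l(\pi)\geq(v-B+R(\pi)^2/B)S(n)$. Tile the space $\R^{2d}$ of end points by
cubes of side $w(n)/\sqrt d$. On the cube with index $j\in\Z^{2d}$ we have
$R(\pi)\geq R_j=(c|j|-C)_+$. By stationarity of $\Lh_n$,
$$\Pb(G_v)\leq\sum_jF(v-B+R_j^2/B)\leq F(v-B)^{3/4}\sum_jF(R_j^2/B)^{1/4}
\leq C_BF(v-B)^{3/4},$$
with $C_B\geq1$. If $Z\geq vS(n)$, two competitive polymers without a common
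point are disjoint witnesses of $G_v$. By the BK inequality, the event of the
lemma therefore has probability at least
\begin{equation}\label{diff}
F(v)-C_B^2F(v-B)^{3/2}.
\end{equation}
Let $f=4C_B^4F$. Choose $v_0\geq B$, depending only on $B$, with
$f(v_0)\leq e^{-1}$, and put $v_i=v_0+iB$. If (\ref{diff}) is less than $F(v)/2$
at $v=v_i$, then $f(v_i)\leq f(v_{i-1})^{3/2}$. If this happens for all
$1\leq i\leq i_0$, then $F(v_{i_0})\leq\exp(-(3/2)^{i_0})$. For a large
$i_0=i_0(B)$ this contradicts (\ref{F}). So for some $i\leq i_0$ the quantity
(\ref{diff}) is at least $F(v_i)/2\geq c_B$.
\end{proof}

We now repeat the attempt in each slab, much as one iterates over annuli to prove
confluence of geodesics in Liouville quantum gravity~\cite{GM}.

\begin{prop}\label{confl}
Let $1\leq\ell\leq T$ be integers and $\Lambda=T/\ell$. With probability at least
$1-C\Lambda^{-c}$, any two maximizers on $[0,T]$ which satisfy
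\begin{equation}\label{class}
|\pi(0)|\leq w(\ell),\qquad|\pi(T)|\leq\Lambda^{1/16}w(T)
\end{equation}
have a common Poisson point at a time in $(\ell,T)$.
\end{prop}
\begin{proof}[\sc Proof]
We may assume that $\Lambda$ is large. Let $D\geq1$ be a constant, fixed below.
Call $k$ \emph{quiet} if $\Xi_i\leq D+|i-k|$ for all $i\neq k$. This puts no
condition on the slab $k$ itself.

\emph{First step.} We claim that there are an integer $I$ and a constant $B=B(D)$
with the following property. If $I<k\leq K/2$ and $k$ is quiet, then the portion
in slab $k$ of every maximizer satisfying (\ref{class}) is $B$-competitive.

Below $C'$ may depend on $I$ and $D$, while $C$ does not. Let
$R=\max(|x_{k-1}|,|x_k|)/w_k$. Apply Lemma~\ref{loc} separately on $[0,t_{k-1}]$
and on $[t_k,T]$. The terms coming from (\ref{class}) are bounded by $C'w_k$,
because $2^{k/4}w_1\leq Cw_k$ and
$$2^{-7(K-k)/8}\Lambda^{1/16}w_K\leq C2^{-(K-k)/8+K/16}w_k\leq Cw_k .$$
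Hence for $1\leq i\leq I$
\begin{equation}\label{pos}
|x_{k-i}|\leq(C2^{-7i/8}R+C')w_k,\qquad|x_{k+i}|\leq(C2^{i/4}R+C')w_k .
\end{equation}

On $[t_{k-I},t_{k+I}]$, with $I\geq3$, we compare $\pi$ with a chain of
maximizers having the same end points. At $t_{k-1}$ and $t_k$ the chain passes
through a pair attaining the maximum $Z$ of slab $k$. At the other intermediate
$t_i$ it passes through $0$. In each slab we split the length into $\Lh$ and the
quadratic term. By (\ref{pos}) the quadratic terms of the chain add up to at most
$$C\,\frac{|x_{k-I}|^2}{t_{k-I}}+C\,\frac{|x_{k+I}|^2}{t_{k+I}}+CS_k
\leq(C2^{-I/2}R^2+C')S_k .$$
Those of $\pi$ add up to at least $\max_{i=k-1,k}|x_i-x_{k-I}|^2/2t_k$. We fix
$I$ so large that the first sum is at most $(R^2/16+C')S_k$ and the second is at
least $(R^2/8-C')S_k$. Since $k$ is quiet, the terms $\Lh$ of the slabs other
than $k$ are bounded by $C'(1+R)S_k$ for both paths. As $\pi$ is a maximizer, its
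portion in slab $k$ has
$$\hat l\geq Z+(R^2/16-C'R-C')S_k .$$
This proves the claim.

\emph{Second step.} Let $\mathcal M_k$ be the event that the conclusion of
Lemma~\ref{meet} holds in slab $k$ and that $\Xi_k\leq D'$. For a large constant
$D'=D'(B)$ we have $\Pb(\mathcal M_k)\geq q$, with $q=q(B)\in(0,1/2]$. It
suffices to show that, with probability $1-Ce^{-cK}$, the event $\mathcal M_k$
occurs for some quiet $k\in(I,K/2]$.

Write the law of slab $k$ as $q\,\Pb(\,\cdot\,|\mathcal M_k)+(1-q)\Pb_k^0$, where
$\Pb_k^0\leq2\Pb$. We first sample all slabs from $\Pb^0_k$, obtaining variables
$\Xi_k^0$. Then we mark each slab independently with probability $q$, and
resample the marked ones from $\Pb(\,\cdot\,|\mathcal M_k)$. In the first sample
the index $i$ prevents at most $2(\Xi_i^0-D)_+$ indices from being quiet.
Moreover
$$\Pb\Big(\sum_i2(\Xi_i^0-D)_+\geq K/4\Big)\leq e^{-cK/8}(1+Ce^{-cD})^K
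\leq e^{-cK/16}$$
for a large $D$. This choice of $D$ does not depend on $q$. Outside the above
event we can select $cK$ quiet indices in $(I,K/2]$ at mutual distances larger
than $2D'$. Each of them is, independently and with probability at least
$q(1-q)^{2D'}$, marked and without another mark within distance $D'$. Such an
index $k$ is still quiet after the resampling, since the other marked slabs $i$
have $\Xi_i\leq D'<|i-k|$. And $\mathcal M_k$ occurs by construction.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm1}:}
By a shear we may take $y_1=0$. Let $r=|y_2|>0$.

\begin{proof}[{\sc Proof of} $i)$]
If $J>s$ then $\pi_1(s)=\pi_2(s)$. So one of the two polymers is at distance at
least $\rho\,w(n)/2$ from its straight line, and the first bound in (\ref{trans})
applies.
\end{proof}

\begin{proof}[{\sc Proof of} $ii)$]
For the lower bound consider the end points $iy_2$, $0\leq i\leq N$, with
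$N=\lceil C/\rho\rceil$. By $i)$ the maximizers to $0$ and $Ny_2$ use different
points of the layer $s+\frac12$ with probability at least $1/2$. In that case the
same is true for some consecutive pair. By shear invariance $N\,\Pb(J<s)\geq1/2$.

For the upper bound we may assume $\rho\leq1/4$. Suppose first that $s\geq t/2$,
so that $r\leq2\rho\,w(n)$. Let $\ell\leq n$ be the least positive integer with
$w(\ell)\geq r$. Either $\ell=1$ or $w(\ell)\leq Cr$. By Proposition~\ref{scale}
$i)$, the ratio $\Lambda=n/\ell$ satisfies $\Lambda^{-1}\leq C(\rho+n^{-1})$. By
(\ref{trans}) both $|\pi_i(s)|$ are at most $\Lambda^{1/16}w(n)$, except with
probability $C\exp(-c\Lambda^{1/8})$. Now apply Proposition~\ref{confl} with
$T=n$ and with time running backwards from $t$. It gives
$\Pb(J<s)\leq C\Lambda^{-c}$.

Next let $s<t/2$, so that $n=s$. If $t/s\leq\rho^{-1/2}$, we use
$\Pb(J<s)\leq\Pb(J<\lceil t/2\rceil)$. The parameter belonging to the time
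$\lceil t/2\rceil$ is at most $r/w(s)\leq\rho^{1/2}$, so the previous case gives
the result. If $t/s>\rho^{-1/2}$, take $\ell=s$ and
$T=\lfloor s\rho^{-1/2}\rfloor<t$. Then $\Lambda\geq\rho^{-1/2}/2$ and
$Tr/t\leq\rho^{1/2}w(s)\leq w(T)$. By (\ref{trans}) both polymers satisfy
(\ref{class}), except with probability $C\exp(-c\Lambda^{1/8})$.
Proposition~\ref{confl}, now in forward time, gives $\Pb(J<s)\leq C\rho^{c}$.
\end{proof}

\section{Density of branches}

Let $\Gamma_n$ be the set of all maximizers on $[-n,n]$ with
$|\pi(\pm n)|\leq w(n)$. Let $N_n$ be the number of distinct positions $\pi(0)$,
$\pi\in\Gamma_n$.

\begin{thm}\label{thm2}
Let $d\geq1$.
\begin{itemize}
\item[i)] For every $k$ one has $\sup_n\E N_n^k<\infty$.
\item[ii)] The density of branches satisfies (\ref{dens}) for all integers
$0<s<t$.
\end{itemize}
\end{thm}

The second bound in (\ref{trans}), which has not been used so far, follows from
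$ii)$. Indeed the probability of passing through a ball is at most the expected
number of branches in it.

The use of the BK inequality to count disjoint maximizers is borrowed from the
planar work~\cite{BHS}. We need to know that, with positive probability, all
polymers starting in a ball are short. The first lemma provides the necessary
deficit.

\begin{lem}\label{mean}
$\E L_n\leq-cS(n)$ for all $n$.
\end{lem}
\begin{proof}[\sc Proof]
Write $S=S(n)$, $L=L_n$ and $L'=L_n(x,x)$, where $|x|=Aw(n)$. If the two
maximizers share a Poisson point, exchanging their final portions gives
$\Lh_n(0,x)+\Lh_n(x,0)-L-L'\geq A^2S$. This has probability at most $4/A^2$. By
the BK inequality,
$$\Pb(L\geq v,\,L'\geq v)\leq\Pb(L\geq v)^2+4/A^2 .$$
For $S\leq v\leq2S$, Proposition~\ref{scale} $iii)$ and $\E L\leq0$ give
$c\leq\Pb(L\geq v)\leq1/2$. Fixing $A$ large and integrating over these $v$, we
get $\E(L-L')_+\geq cS$.

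Go from $(0,0)$ to $(x,x)$ in $2N$ steps, each of which moves one end point by
$y=x/N$. Every increment of $\Lh_n$ has the law of $\Lh_n(0,y)-L$, whose mean is
zero. Hence
$$\E(L_n(0,y)-L)_+\geq cS/N-A^2S/2N^2\geq c'S$$
for a suitable constant $N$. It remains to show that
$G=\max\{L,L_n(0,y),L_n(0,-y)\}$ has $\E G\leq0$. In each of $M$ successive
intervals of duration $n$ make the best of the three displacements $0,\pm y$.
This is a symmetric random walk. Then return to $0$ in time $Mn$. We obtain
$$0\geq\E L_{2Mn}\geq M\,\E G+\E L_{Mn}-|y|^2/2n .$$
Divide by $M$ and let $M\to\infty$.
\end{proof}

\begin{lem}\label{short}
For each $A\geq1$ there is a $c_A>0$ such that, for all $n$, with probability at
least $c_A$ all polymers on $[0,n]$ with $|\pi(0)|\leq Aw(n)$ have length less
than $-AS(n)$.
\end{lem}
\begin{proof}[\sc Proof]
Apply (\ref{ext}) to an interval of duration $m$, with
$\ell=\lfloor\delta m\rfloor$ and $\Sigma'=2S(3\ell)\leq C\delta^\alpha S(m)$.
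For a small $\delta$, Lemma~\ref{mean} provides $c_0,m_0$ such that
$\Zh=\sup_{|x|,|y|\leq c_0w(m)}\Lh_m(x,y)$ has mean at most $-2c_0S(m)$ when
$m\geq m_0$. Since $\E\Zh^2\leq CS(m)^2$, it follows that
$\Pb(\Zh\leq-c_0S(m))\geq c$.

Let $M$ be a large integer and $n\geq Mm_0$. Cut $[0,n]$ into $M$ blocks of
durations $m=\lfloor n/M\rfloor$ or $\lceil n/M\rceil$. In each block we require
$$\Lh_m(x,y)\leq-c_0S(m)+\frac{|x|^2+|y|^2}{8Mn}\qquad\textrm{for all }x,y .$$
Tile $\R^{2d}$ by cubes of side $c_0w(m)/\sqrt d$. On the cube with index $j$ the
requirement is a decreasing event, of probability at least
$\max(c,1-Ce^{-c|j|^2/M^2})$. By Harris' inequality all requirements hold with a
probability bounded below in terms of $M$.

Assume that they hold. Let $x_0,\ldots,x_M$ be the positions of a polymer at the
ends of the blocks, and let $\mathcal E$ be the sum of the quadratic terms. Then
$|x_i|^2\leq2|x_0|^2+4n\mathcal E$. Since $S(m)\geq cM^{-1/2}S(n)$,
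$$l(\pi)\leq-\mathcal E-c\sqrt M\,S(n)+\frac{2A^2w(n)^2+4n\mathcal E}{4n}
=\big(A^2/2-c\sqrt M\big)S(n).$$
This is less than $-AS(n)$ for a suitable $M=M(A)$. For the finitely many
$n<Mm_0$ we use instead the event that all points in the $n$ layers satisfy
$u\leq\e|z|^2-1/\e$, with $\e$ small.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm2}:}

\begin{proof}[{\sc Proof of} $i)$]
Fix an integer $\tau\in(-n,0]$. Proposition~\ref{scale} $ii)$ bounds the total
length of $\pi\in\Gamma_n$ from below, and its length on $[\tau,n]$ from above.
Hence
\begin{equation}\label{half}
\Pb\big(\textrm{some }\pi\in\Gamma_n\textrm{ has length}<-AS(n)
\textrm{ on }[-n,\tau]\big)\leq Ce^{-cA}.
\end{equation}
The same holds on $[-\tau,n]$.

\emph{Tightness.} Two maximizers which share a Poisson point before time $0$ and
one after time $0$ agree at time $0$, by uniqueness. So if $N_n\geq4^k$, Ramsey's
theorem gives $k$ elements of $\Gamma_n$ which are pairwise disjoint on $[-n,0]$,
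or $k$ which are pairwise disjoint on $[0,n]$. By (\ref{half}), Lemma~\ref{short}
and the BK inequality,
$$\Pb(N_n\geq4^k)\leq Ce^{-cA}+2(1-c_A)^k .$$
Thus for each $\e>0$ there is a $k_0$ with $\Pb(N_n>k_0)\leq\e$ for all $n$.

\emph{Tails.} Let $M\leq n/2$ be a positive integer and
$\ell=\lfloor n/2M\rfloor$. Consider $M$ successive blocks of duration $2\ell$
starting at $-n$, and tile $\R^d$ by cubes of diameter $w(\ell)$. A \emph{link}
consists of a block and one cube at each of its ends. It is \emph{crowded} if the
maximizers between the two cubes take more than $k_0$ positions at the middle
time of the block. By shear invariance this has probability at most $\e$. The
\emph{value} of a link is the supremum $Z$ of $L$ between its cubes. Let
$\lambda=c/S(\ell)$, with $c\leq1$ small. If the indices of the two cubes differ
by $j\in\Z^d$, then $\E e^{2\lambda Z}\leq Ce^{-c|j|^2}$.

Consider chains of $M$ consecutive links whose first cube meets the ball of
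radius $w(n)$. There are at most $CM^d$ such first cubes. Call a chain \emph{bad}
if all its links are crowded, or if one of them has $|j|\geq M$. By the
independence of the blocks and the Cauchy--Schwarz inequality,
$$\E\sum_{\textrm{bad chains}}\ \prod_{\textrm{links}}e^{\lambda Z}
\leq CM^d\big[(C\sqrt\e)^M+MC^Me^{-cM^2}\big]\leq Ce^{-2M},$$
once $\e$ is fixed small enough. So with probability at least $1-Ce^{-M}$ every
bad chain has total value less than $-MS(\ell)$. Since
$MS(\ell)\geq c\sqrt M\,S(n)$, it follows from (\ref{half}) that, with
probability at least $1-Ce^{-c\sqrt M}$, no $\pi\in\Gamma_n$ follows a bad chain.

In that case the elements of $\Gamma_n$ use at most $CM^{3d+1}$ links in all, and
each of them uses a link which is not crowded. Almost surely the position of a
polymer at an interior integer time determines its two adjacent Poisson points,
being their midpoint. So there is a set of at most $Ck_0M^{3d+1}$ Poisson points
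at negative times which meets every $\pi\in\Gamma_n$. The same argument applies
to positive times, and one point from each set determines $\pi(0)$. Therefore
\begin{equation}\label{Ntail}
\Pb(N_n>CM^{6d+2})\leq Ce^{-c\sqrt M}\qquad\textrm{for }M\leq n/2 .
\end{equation}

In view of (\ref{Ntail}) and the Cauchy--Schwarz inequality, it only remains to
bound each moment of $N_n$ by a power of $n$. By (\ref{three}), the supremum $X$
of $|\pi(i)|$ over $\pi\in\Gamma_n$ and $i=0,\pm1$ has Gaussian tails on the
scale $w(n)$. The position $\pi(0)$ is determined by the points used in the
layers $\pm\frac12$. Each of them attains the maximum $V(x)$ of its layer for
some $|x|\leq X$. So it suffices that the number of points attaining $V(x)$ for
some $|x|\leq1$ has all moments. By (\ref{one}), outside an event of probability
$\exp(-ce^v)$ these points satisfy $u-|z|^2\geq-v-C$. The number of such points
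is a Poisson variable with mean $Ce^v$, and the claim follows.
\end{proof}

\begin{proof}[{\sc Proof of} $ii)$]
Shears which fix the origin show that the branches at time $s$ form a stationary
point process. By the first bound in (\ref{trans}), a ball of radius $Cw(n)$
contains a branch with probability at least $1/2$. This is the lower bound.

For the upper bound let $m=\min(\lfloor s/2\rfloor,t-s)$ if $s\geq2$, and $m=1$
if $s=1$. Then $n/3\leq m\leq n$. Consider the maximizers from the origin to
$\R^d\times\{t\}$ with $|\pi(s)|\leq w(m)$. Let $R$ be the supremum of
$|\pi(s\pm m)|/w(m)$ over them. The position at time $s-m$ is controlled by
(\ref{local}), with time running backwards from $s$; for $s=1$ it is $0$. The
position at time $s+m$ is then controlled by (\ref{three}). Hence
$\Pb(R\geq A)\leq Ce^{-cA^2}$.

Tile the space of pairs $(\pi(s-m),\pi(s+m))$ by cubes of side $w(m)/\sqrt d$. By
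shear invariance, the number of positions at time $s$ arising from one cube is
bounded by a copy of $N_m$. So the expected number of branches in the ball of
radius $w(m)$ is at most
$$\sum_{j\in\Z^{2d}}\Pb(R\geq c|j|-C)^{1/2}\,(\E N_m^2)^{1/2}\leq C .$$
Since $w(m)\geq c\,w(n)$, this proves (\ref{dens}).
\end{proof}

\end{document}
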